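# Very ample polarizations of type $(1,\dots,1,d)$: the Debarre–Hulek–Spandaw problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the polarization of a general complex abelian variety of dimension $g\ge3$ and type $(1,\dots,1,d)$ is very ample if and only if $d\ge 2g+3$. The best previous sufficient condition was $d>2^g$. We also prove the conjecture of Debarre, Hulek and Spandaw on the dimensions of the ramification and non-embedding loci, apart from the one case disproved by Iyer. In that case we show that the map is an immersion with finitely many multiple points.

## 1. Introduction

Let $L$ be an ample line bundle of type $(1,\dots,1,d)$ on a complex abelian variety $X$ of dimension $g$. If $|L|$ is base-point-free, it defines a finite morphism $\phi:X\to\mathbb P^{d-1}$. Let $R\subset X$ be the locus where $d\phi$ is not injective, and put
$$F=R\cup\{p\in X:\ \phi(p)=\phi(p')\text{ for some }p'\ne p\}.$$
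Both sets are closed, $\phi$ embeds $X\setminus F$, and $L$ is very ample exactly when $F=\emptyset$.

### Previous results

Let $g\ge3$ and let $(X,L)$ be general. Debarre, Hulek and Spandaw [DHS] proved that:

- $|L|$ is base-point-free if and only if $d>g$;
- $\phi$ is birational onto its image if and only if $d\ge g+2$;
- $L$ is very ample if $d>2^g$.

They also proved the lower bounds
$$\dim R\ge 2g-d,\qquad \dim F\ge 2g+1-d \tag{1}$$
whenever the right sides are nonnegative [DHS, Theorem 1]. They conjectured that for all $d>g$ the ramification locus has dimension $2g-d$, and that $\phi$ is an embedding outside a closed set of dimension $2g+1-d$ [DHS, Conjecture 4]. Here negative dimension means empty. In particular, $L$ would be very ample for $d\ge2g+2$.

Iyer [Iy, Theorem 1.3] showed that $L$ is never very ample when $g\ge3$ and $d\le 2g+2$. This disproves the second assertion for $d=2g+2$.

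To my knowledge, very ampleness has remained open throughout the range $2g+3\le d\le 2^g$. Later criteria are also exponential in $g$. For example, Ito proved that a general $(X,L)$ of type $(1,\dots,1,d)$ is projectively normal if and only if $d\ge2^{g+1}-1$ [It1], and that a general $(X,L)$ of any type is projectively normal if $\chi(L)>2^{2g-1}$ [It2].

### New results

**Theorem 1.** *Let $(X,L)$ be a general polarized abelian variety of dimension $g\ge3$ and type $(1,\dots,1,d)$, with $d>g$.*

1. *$L$ is very ample if and only if $d\ge 2g+3$.*
2. *$\dim R=2g-d$ for $d\le 2g$, and $R=\emptyset$ for $d\ge 2g+1$.*
3. *$\dim F=2g+1-d$ for $d\le 2g+1$. For $d=2g+2$, the set $F$ is finite and nonempty.*

The lower bounds and the non-embedding statements are those of [DHS] and [Iy]. We prove the matching upper bounds. For instance, a general abelian fourfold of type $(1,1,1,11)$ embeds in $\mathbb P^{10}$.

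**Corollary 2.** *For $g\ge3$, a general polarization of any type $(d_1,\dots,d_g)$ with $d_g\ge2g+3$ is very ample.*

### Method

The starting point is Malikiosis's construction of Gabor frames in general linear position [Ma]. He gives the $n$-th coordinate of the finite Weyl–Heisenberg representation the weight $q^{n^2}$. Convexity then isolates a term with consecutive indices, and nonvanishing reduces to Vandermonde determinants.

The space $H^0(X,L)$ is the same representation. We use theta functions in which the weight $q^{n^2}$ isolates, near each point, a block of at least $d-1$ consecutive indices. On that block, the rescaled sections tend to
$$z^n\prod_{i=1}^{g-1}(1-w_i\lambda_i^n).$$
The role of the Vandermonde determinant is played by two zero estimates for such sequences, Propositions 4 and 6. They too are proved by isolating extremal terms, one $\lambda_i$ at a time. Our family is obtained from those of [DHS] by specializing the periods and letting the remaining elliptic curve degenerate.

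Sections 2–4 are purely algebraic. Sections 5–6 apply them with $h=g-1$.

## 2. Configurations and valuations

Let $P\subset\mathbb Z$ be finite. A *$P$-edge* is a real interval $I=[a,b]$, where $a<b$ are consecutive elements of $\mathbb Z\setminus P$. We always write $a,b$ for the endpoints of $I$, and $\ell_I=b-a$.

A *configuration* $(P,S)$ consists of $P$ and a finite set $S$ of $P$-edges. Its *size* is $|P|+|S|$. It is *even* if an even number of $P$-edges lies between any two successive members of $S$. A function $f$ on $\mathbb Z\setminus P$ is *level on $S$* if $f(a)=f(b)$ for all $[a,b]\in S$.

We use three constructions. The first two preserve levelness.

* **Adding a point $n$ to $P$.** The two edges ending at $n$ merge. We keep the merged edge in $S$ exactly when both were in $S$. The size does not decrease. If it is unchanged, evenness is preserved.
* **Removing a point $n$ from $P$.** We discard the member of $S$ containing $n$, if there is one. The size drops by at most $2$.
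* **Blocks.** Let $N$ be a finite set of consecutive integers. The $P$-edges with both endpoints in $N$ form an even configuration of size at least $|N\cup P|-1$.

In Sections 2–4, $K$ is any field of characteristic zero, and $\lambda_1,\dots,\lambda_h\in K$ are algebraically independent over $\mathbb Q$. By the *valuation at $\lambda_i$* we mean a real valuation $v$ on $K$ which is trivial on $k_i=\mathbb Q(\lambda_j:j\ne i)$ and has $v(\lambda_i)=1$. One is obtained by extending the $\lambda_i$-adic valuation of $k_i(\lambda_i)$. Its residue field contains $k_i$, which allows induction on $h$. A bar denotes reduction.

Let $S$ be a finite set of at least two intervals with integer endpoints and disjoint interiors. Call a family $(\varepsilon_I)_{I\in S}$ in $K$ *peaked* if $\min_I v(\varepsilon_I)$ is finite and is attained either at exactly one interval, or at exactly two which are successive or are the first and the last. We call these intervals the *minimizers*.

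**Lemma 3.** *Let $v(\lambda)=1$.*

*(a) Let $x,y\in K^*$, with $\omega=v(x)\le\omega'=v(y)$. Assume that neither equals $\lambda^n$ for an endpoint $n$. If $\omega<\omega'$, assume that each interval satisfies $b\le\omega$ or $a\ge\omega'$. Then*
$$D_I=\frac{\lambda^b-\lambda^a}{(\lambda^a-x)(\lambda^b-y)}$$
*is peaked. If $\omega=\omega'$ is not an endpoint of $I$, then $v(D_I)=\operatorname{dist}(\omega,I)-\omega$.*

*(b) Suppose $v(\alpha_I)=c+a$ and $v(\beta_I)=c'-b$, where the constants $c,c'\in\mathbb R\cup\{\infty\}$ are not both infinite. Then $(\alpha_I+\beta_I)$ is peaked.*

*Proof.* (a) If $b\le\omega$, then $v(D_I)\le-b$, with equality when $b<\omega$. If $a\ge\omega'$, then $v(D_I)\le a-\omega-\omega'$, with equality when $a>\omega'$. If $a<\omega=\omega'<b$, then $v(D_I)=-\omega$. So the valuations strictly decrease along the intervals on the left and strictly increase along those on the right. An interval of the third kind is the unique minimizer.

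(b) The least of all the numbers $v(\alpha_I),v(\beta_I)$ can be attained only by the first $\alpha_I$ and the last $\beta_I$. These belong to different intervals, so they cannot cancel. ∎

## 3. The additive zero estimate

Call $\zeta\in K(t)$ *elementary* if $\zeta=1/(t-x)$ with $x\in K^*$, or $\zeta=\alpha t+\beta/t\neq0$. In the second case, call it a *monomial* if $\alpha\beta=0$.

**Proposition 4.** *Let $h\ge0$ and let $\zeta_1,\dots,\zeta_h$ be elementary. Let $P$ be their pole set, that is, the set of $n\in\mathbb Z$ such that $\lambda_i^n$ is a pole of $\zeta_i$ for some $i$. Suppose that*
$$\gamma n+\sum_{i=1}^h\delta_i\,\zeta_i(\lambda_i^n),\qquad (\gamma,\delta_1,\dots,\delta_h)\in K^{h+1}\setminus\{0\},$$
*is level on a finite set $S$ of $P$-edges. Then the size of $(P,S)$ is*

*(a) at most $2h+1$;*

*(b) at most $2h$ if the configuration is even;*

*(c) at most $2h-1$ if some $\zeta_i$ is a monomial.*

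*Proof.* Put $\Delta_I\zeta_i=\zeta_i(\lambda_i^b)-\zeta_i(\lambda_i^a)$. The hypothesis is
$$\gamma\ell_I+\sum_i\delta_i\Delta_I\zeta_i=0\qquad(I\in S). \tag{2}$$
We prove the three statements together by induction on $h$. For $h=0$, both $P$ and $S$ are empty.

Let $h\ge1$. When proving (c), assume $\zeta_1=t^{\pm1}$ and call the indices $i\ge2$ *eligible*. When proving (a) or (b), all indices are eligible. Call $i$ *isolated* if it contributes a point $n_i$ to $P$ which no other index contributes.

**Case 1: some eligible index, say $h$, is not isolated.** Take the valuation at $\lambda_h$. For $i<h$, add a constant to $\zeta_i$ and rescale it, adjusting $\delta_i$, so that it reduces to an elementary function $\bar\zeta_i$. This is clearly possible except for $1/(t-x)$ with $v(x)<0$. There we use
$$-x^2\Big(\frac1{t-x}+\frac1x\Big)=\frac t{1-t/x}.$$
Monomials reduce to monomials.

The pole set $P^*$ of $\bar\zeta_1,\dots,\bar\zeta_{h-1}$ contains $P$, because $h$ is not isolated. Adding points gives a configuration $(P^*,S^*)$ on which (2) holds. If $|S^*|\le1$, its size is at most $h$ and we are done. So assume $|S^*|\ge2$.

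Put $\varepsilon_I=\delta_h\Delta_I\zeta_h$. If $\delta_h\ne0$, this family is peaked by Lemma 3, and we let $E$ be its set of minimizers. If $\delta_h=0$, let $E=\emptyset$.

Divide (2) by an element of least valuation among $\gamma$, the $\delta_i$ with $i<h$, and the $\varepsilon_I$ with $I\in S^*$. Then reduce. The reduced coefficients $\bar\gamma,\bar\delta_1,\dots,\bar\delta_{h-1}$ are not all zero, since otherwise (2) would force every $\bar\varepsilon_I$ to vanish as well. Moreover $\bar\varepsilon_I=0$ outside $E$. So the induction hypothesis applies to $(P^*,S^*\setminus E)$. As $|E|\le2$, this gives (a) and (c).

For (b), suppose that $(P,S)$ is even of size $2h+1$. By (a) for $h-1$, adding points did not increase the size, and $|E|=2$. Hence $(P^*,S^*)$ is even. Discarding two successive edges, or the first and the last, preserves evenness. So $(P^*,S^*\setminus E)$ is even of size $2h-1$, contrary to (b) for $h-1$.

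**Case 2: all eligible indices are isolated.** Then $|P|=h$ in (a) and (b), and $|P|=h-1$ in (c). We may therefore assume $|S|>h$.

Let $W\subset K^S$ be spanned by the vector $(\ell_I)_I$ and the $h$ vectors $(\Delta_I\zeta_i)_I$. By (2), $\dim W\le h$, so $W^\perp\ne0$. Identify $(c_I)\in K^S$ with the finitely supported function $\mu=\sum_I c_I(\mathbf 1_b-\mathbf 1_a)$ on $\mathbb Z$. This identification is injective.

Suppose $\delta_i\ne0$. Then $W$ is spanned by the other $h$ vectors, whose entries lie in $k_i$. So $W^\perp$ has a basis of $k_i$-valued functions $\mu$. Each satisfies
$$\sum_{n\notin P}\mu(n)\zeta_i(\lambda_i^n)=0 \tag{3}$$
identically in the indeterminate $\lambda_i$.

For $\zeta_i=t^{\pm1}$, (3) forces $\mu=0$. Thus $\delta_1=0$ in (c), and (c) follows from (a) for $h-1$.

If $i$ is isolated, use $1/(\lambda^{-j}-1)=-1-1/(\lambda^j-1)$. Then (3) says that
$$\sum_{j>0}\frac{\mu(n_i+j)-\mu(n_i-j)}{\lambda_i^j-1}$$
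is constant. The largest $j$ with a nonzero numerator would give a pole at a primitive $j$-th root of unity. Hence every $\mu\in W^\perp$ is symmetric about $n_i$.

A nonzero finitely supported function has at most one centre of symmetry. So at most one $\delta_i$ is nonzero, and by (2) exactly one is. Then $(\Delta_I\zeta_i)_I$ is proportional to $(\ell_I)_I$. By Lemma 3(a), applied to the valuation at $\lambda_i$, all edges in $S$ have the same distance $r$ from $n_i$. Since $|S|>h$, we get $|S|=2$ and $h=1$. The size is $3$, which proves (a). Exactly $2r-1$ $P$-edges lie between the two members of $S$, so the configuration is not even. This proves (b). ∎

## 4. The multiplicative zero estimate

A *pair* $(A,B)$ consists of two nonzero polynomials of degree at most one. Let $x,y\in K\cup\{\infty\}$ be their zeros, where a constant polynomial has its zero at $\infty$. The pair is

* *degenerate* if $x=y$ or $\{x,y\}=\{0,\infty\}$, that is, if $A/B$ is a constant times a power of $t$;
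* *anchored* if $x$ or $y$ lies in $\{0,\infty\}$.

We first study one nondegenerate pair. Let $v(\lambda)=1$ and put
$$M=A/B,\qquad Z=\{n\in\mathbb Z:A(\lambda^n)B(\lambda^n)=0\},\qquad e=|Z|\le2 .$$
Put $\omega=v(x)$ and $\omega'=v(y)$, with $v(0)=\infty$ and $v(\infty)=-\infty$. An interval is *clean* if it contains neither $\omega$ nor $\omega'$. Note that $Z\subset\{\omega,\omega'\}$.

**Lemma 5.** *Let $S$ be a finite set of intervals with disjoint interiors and endpoints in $\mathbb Z\setminus Z$. Put $r_I=M(\lambda^b)/M(\lambda^a)$. Suppose that there is $s\in\mathbb R$ with $v(r_I)=s\ell_I$ for all $I\in S$. Suppose also that one of the following holds:*

* *$e\le1$ and $|S|\ge4-e$;*
* *$e=2$ and $|S|\ge3$;*
* *the pair is anchored and $|S|\ge3-e$.*

*Then $s\in\mathbb Z$, and the elements $\varepsilon_I=\lambda^{-s\ell_I}r_I-1$ have the following properties.*

*(i) $v(\varepsilon_I)>0$ for clean $I$.*

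*(ii) At most $2-e$ intervals are not clean, and at most $1-e$ if the pair is anchored.*

*(iii) $(\varepsilon_I)$ is peaked, and every interval meeting $Z$ is a minimizer. If the pair is anchored, the numbers $v(\varepsilon_I)$ are distinct.*

*Proof.* Exchanging $A$ and $B$ inverts the unit $1+\varepsilon_I$ and preserves $v(\varepsilon_I)$. So assume $\omega\le\omega'$.

Put $V(n)=v(M(\lambda^n))$. Away from $\omega$ and $\omega'$, it agrees with a continuous function $\psi$ of slope $-1$ on $(\omega,\omega')$ and slope $0$ elsewhere. If $\omega<\omega'$, then $V(\omega)\ge\psi(\omega)$ and $V(\omega')\le\psi(\omega')$ whenever these values are defined. By hypothesis, $V$ has slope $s$ between the endpoints of each interval.

*A clean interval exists.* Each of $\omega,\omega'$ lies in at most two intervals. It lies in at most one if the corresponding zero is a power of $\lambda$, and in none if it is infinite. So if no interval is clean, then $e\le1$, $|S|=4-e$, and one of $\omega,\omega'$ is the common endpoint of two intervals which do not contain the other. One of these two intervals has slope at least $0$ and the other has slope at most $-1$. This is a contradiction.

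On a clean interval, the same term of $A$ strictly dominates at both endpoints, and likewise for $B$. This gives $s\in\{0,-1\}$ and (i). When $s=0$ and $x,y\neq\infty$, direct calculation gives
$$\varepsilon_I=(x-y)D_I, \tag{4}$$
where $D_I$ is the expression in Lemma 3.

*Suppose $\omega=\omega'$.* Then $x,y\in K^*$, $s=0$ and $e\le1$. At most two intervals contain $\omega$, and at most one if $e=1$. This is (ii). Statement (iii) follows from (4) and Lemma 3(a).

*Suppose $\omega<\omega'$.* We claim that neither number is interior to the union of the intervals. Suppose that $\omega$ is. Let $[a,b]$ be the union of the one or two intervals containing it. Then $a<\omega<b$ and $V(b)-V(a)=s(b-a)$. If $\omega'>b$, this gives $-1<s<0$, which is false. If $\omega'\le b$, a clean interval must lie outside $[\omega,\omega']$, so $s=0$. But $V(b)\le\psi(b)<\psi(a)=V(a)$, again a contradiction. The argument for $\omega'$ is symmetric.

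Thus each of $\omega,\omega'$ lies in at most one interval, and only as an endpoint. In particular no interval meets $Z$, and (ii) follows.

Intervals inside $[\omega,\omega']$ have slope at most $-1$, and the others have slope at least $0$. So either all intervals are outside and $s=0$, or all are inside and $s=-1$.

Let $s=0$. If the pair is not anchored, (iii) follows from (4) and Lemma 3(a). If $y=0$, then $v(\varepsilon_I)=\omega-b$. If $x=\infty$, then $\varepsilon_I=(\lambda^a-\lambda^b)/(\lambda^b-y)$ has valuation $a-\omega'$. In both cases (iii) holds.

Let $s=-1$. Up to a constant, $M=t^{-1}(1-t/x)/(1-y/t)$. Hence $1+\varepsilon_I=(1+\alpha_I)(1+\beta_I)$, where
$$\alpha_I=\frac{(\lambda^a-\lambda^b)/x}{1-\lambda^a/x},\qquad \beta_I=\frac{y(\lambda^{-b}-\lambda^{-a})}{1-y\lambda^{-b}}.$$
Since the slope is exactly $-1$, both denominators are units, and so is $1+\alpha_I$. Thus $\varepsilon_I=\alpha_I+(1+\alpha_I)\beta_I$ is a sum of terms of valuations $a-\omega$ and $\omega'-b$. Lemma 3(b) applies. If the pair is anchored, one of the two terms is always zero, so the valuations are distinct. ∎

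**Proposition 6.** *Let $(A_i,B_i)$, $1\le i\le h$, be pairs, not all degenerate. Let $P$ be their zero set, that is, the set of $n\in\mathbb Z$ with $\prod_iA_i(\lambda_i^n)B_i(\lambda_i^n)=0$. Suppose that*
$$u^n\prod_{i=1}^h\frac{A_i(\lambda_i^n)}{B_i(\lambda_i^n)},\qquad u\in K^*,$$
*is level on a finite set $S$ of $P$-edges. Then the size of $(P,S)$ is*

*(a) at most $2h+2$;*

*(b) at most $2h$ if some pair is anchored.*

*Proof.* We prove both statements by induction on $h$. In (a), put $\sigma=2h+2$ and call all indices eligible. In (b), put $\sigma=2h$, assume that pair $1$ is anchored, and call the indices $i\ge2$ eligible. Suppose that the size exceeds $\sigma$.

A degenerate pair can be absorbed into $u^n$, up to a constant factor. If it is anchored, it contributes nothing to $P$, and (a) for $h-1$ bounds the size by $2h$. Otherwise it contributes at most one point, whose removal costs at most $2$, and induction bounds the size by $\sigma$. So all pairs are nondegenerate.

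Put $M_i=A_i/B_i$, and let $e_i$ be the number of integers $n$ with $A_i(\lambda_i^n)B_i(\lambda_i^n)=0$.

**Step 1: some eligible index has $e_i\le1$.** Suppose not. Then for $i\ge2$ the function $M_i$ is a constant multiple of an element of $\mathbb Q(\lambda_i)(t)$. Take the valuation at $\lambda_1$ and use the notation of Lemma 5 for pair $1$. Levelness gives $u^{\ell_I}r_I\in k_1^*$, so $v(r_I)=-v(u)\ell_I$.

In (a) we have $e_1=2$ and $|S|\ge3$. In (b) we have $|P|\le 2h-2+e_1$, so $|S|\ge3-e_1$. Hence Lemma 5 applies. In (a) all edges are clean, and in (b) at least two are.

For clean $I,J$, the element
$$(1+\varepsilon_I)^{\ell_J}/(1+\varepsilon_J)^{\ell_I}=r_I^{\ell_J}/r_J^{\ell_I}$$
lies in $k_1$ and has residue $1$. It therefore equals $1$. Since the residue characteristic is zero, $v(\varepsilon_I)=v(\varepsilon_J)$. This contradicts Lemma 5(iii).

**Step 2: reduction.** We may now assume that $h$ is eligible and $e=e_h\le1$. Take the valuation at $\lambda_h$ and use the notation of Lemma 5 for pair $h$.

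For $i<h$, scale $A_i$ and $B_i$ to have integral coefficients and nonzero reductions. An anchored pair reduces to an anchored pair. Let $P^*$ be the zero set of the $h-1$ reduced pairs. Then $|P^*|\le2h-2$ in (a), and $|P^*|\le2h-3$ in (b).

Since $P\subset P^*\cup Z$, adding points gives a configuration $(P^*\cup Z,S^*)$ with
$$|P^*|+|S^*|\ge\sigma+1-e. \tag{5}$$
In particular $|S^*|\ge4-e$. At its endpoints, the factors with $i<h$ are units. So Lemma 5 applies with $s=-v(u)$. The element $u_1=u\lambda_h^s$ is a unit, and
$$u_1^{\ell_I}(1+\varepsilon_I)\prod_{i<h}\frac{M_i(\lambda_i^b)}{M_i(\lambda_i^a)}=1\qquad(I\in S^*). \tag{6}$$

Let $S'$ be the set of clean edges. They do not meet $Z$, so they are $P^*$-edges. By (5) and Lemma 5(ii),
$$|P^*|+|S'|\ge\sigma-1. \tag{7}$$
Reducing (6) shows that $\bar u_1^{\,n}\prod_{i<h}\bar A_i(\lambda_i^n)/\bar B_i(\lambda_i^n)$ is level on $S'$. If some reduced pair were nondegenerate, induction would bound the left side of (7) by $\sigma-2$. So all reduced pairs are degenerate.

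**Step 3: linearization.** Now $|P^*|\le h-1$ in (a), and $|P^*|\le h-2$ in (b). By (7), $|S'|>|P^*|$. Each edge of length greater than one contains a point of $P^*$ in its interior. Hence some clean edge $I_0$ has length one.

For $i<h$, we can write
$$M_i(t)=c_it^{j_i}\bigl(1+\delta_i\xi_i(t)\bigr),\qquad v(\delta_i)>0,$$
where $\xi_i$ reduces to an elementary function $\zeta_i$. Indeed, let $x,y$ be the zeros of the pair. Since the reduced pair is degenerate, one of the following identities applies:
$$\begin{aligned}
\frac{t-x}{t-y}&=1+\frac{y-x}{t-y}&&(\bar x=\bar y\ne\infty),\\
\frac{1-t/x}{1-t/y}&=1+\frac{(1/y-1/x)\,t}{1-t/y}&&(\bar x=\bar y=\infty),\\
\frac{1-x/t}{1-t/y}&=1+\frac{t/y-x/t}{1-t/y}&&(\bar x=0,\ \bar y=\infty),\\
\frac{1-t/x}{1-y/t}&=1+\frac{y/t-t/x}{1-y/t}&&(\bar x=\infty,\ \bar y=0).
\end{aligned}$$
Take for $\delta_i$ a coefficient of least valuation in the numerator on the right. The pole set of the $\zeta_i$ is exactly $P^*$. In (b), $\zeta_1$ is a monomial.

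Write $u_1\prod_{i<h}\lambda_i^{j_i}=1+\gamma$. Equation (6) for $I_0$ gives $v(\gamma)>0$. Then (6) gives $v(\varepsilon_I)>0$ for every $I\in S^*$.

Let $\pi$ be an element of least valuation among $\gamma$, the $\delta_i$ and the $\varepsilon_I$. Expanding (6) to first order gives
$$\overline{\gamma/\pi}\;\ell_I+\sum_{i<h}\overline{\delta_i/\pi}\;\Delta_I\zeta_i+\overline{\varepsilon_I/\pi}=0\qquad(I\in S^*).$$
The residues of $\gamma/\pi$ and the $\delta_i/\pi$ are not all zero, since otherwise those of the $\varepsilon_I/\pi$ would all vanish too.

Discard the minimizers of $(\varepsilon_I)$, of which there are at most two. On the remaining edges the last term vanishes. By Lemma 5(iii) these edges do not meet $Z$, so they are $P^*$-edges. By (5), they form with $P^*$ a configuration of size at least $\sigma-1-e\ge\sigma-2$. But Proposition 4(a), respectively 4(c), applied with $h-1$ functions, bounds this size by $\sigma-3$. ∎

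## 5. Theta functions with quadratic weights

Fix $g\ge3$ and $d>g$, and put $h=g-1$. Fix algebraically independent complex numbers $\lambda_1,\dots,\lambda_h$ of modulus $1$.

### The family

For $0<q<1$, let $X_q$ be the quotient of $(\mathbb C^*)^g$, with coordinates $(z,w_1,\dots,w_h)$, by the group generated by
$$T_0:\ z\mapsto q^{2d}z,\ \ w_j\mapsto\lambda_j^dw_j\ \ (\text{all }j),\qquad\quad T_i:\ z\mapsto\lambda_iz,\ \ w_i\mapsto qw_i\quad(1\le i\le h).$$
Here $T_i$ fixes $w_j$ for $j\neq i$. Put
$$\vartheta(w)=\sum_{k\in\mathbb Z}(-1)^kq^{k(k-1)/2}w^k,\qquad \Theta_j(z,w)=\sum_{n\equiv j\ (\mathrm{mod}\ d)}q^{n^2}z^n\prod_{i=1}^h\vartheta(\lambda_i^nw_i).$$

Use the coordinates $w_i=e^{2\pi\sqrt{-1}z_i}$ and $z=e^{2\pi\sqrt{-1}z_g/d}$. Then $X_q$ has period matrix $(\tau,\operatorname{diag}(1,\dots,1,d))$, where the nonzero entries of $\tau$ are
$$\tau_{ii}=\frac{\log q}{2\pi\sqrt{-1}},\qquad \tau_{ig}=\tau_{gi}=\frac{d\arg\lambda_i}{2\pi}\quad(i\le h),\qquad \tau_{gg}=\frac{2d^2\log q}{2\pi\sqrt{-1}}.$$
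This matrix is symmetric with positive definite imaginary part. Up to a common translation, the $\Theta_j$ are the classical theta functions with characteristics $(0,\dots,0,j/d)$. They form a basis of sections of an ample line bundle $L_q$ of type $(1,\dots,1,d)$; see [BL] or [DHS, §4].

With $\tilde w=q/w$, we have
$$\vartheta(tw)=\sum_{k\in\mathbb Z}(-t)^kw^{k(k+1)/2}\tilde w^{k(k-1)/2}=1-tw-t^{-1}\tilde w+w\tilde w\,(\cdots). \tag{8}$$
As a series in two independent variables, this converges locally uniformly on $|w\tilde w|<1$, uniformly for $|t|=1$.

### Limits of points

Consider a sequence $q=q_\nu\to0$ and points $p_\nu\in X_{q_\nu}$. After passing to a subsequence, we can choose representatives $(z_\nu,w_\nu)$ with
$$|z_\nu|=q^{-2c_\nu},\quad c_\nu\to c\in\mathbb R,\qquad w_{i,\nu}\to w_i^0\in\mathbb C,\qquad q/w_{i,\nu}\to0 .$$
To do so, use $T_0$ to arrange $0\le c_\nu\le d$. Then use $T_i$ to arrange $q^{1/2}\le|w_{i,\nu}|\le q^{-1/2}$, and apply $T_i$ once more if $w_{i,\nu}\to\infty$.

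We call such a sequence *normalized*. An index $i$ is *nodal* if $w_i^0=0$. Put
$$f(n)=\prod_{i=1}^h(1-w_i^0\lambda_i^n),\qquad P=\{n\in\mathbb Z:f(n)=0\},\qquad N=\{n\in\mathbb Z:|n-c|<d/2\}.$$
Then $|P|\le h$, and $|P|\le h-1$ if some index is nodal. Also $|N|=d$, unless $c+d/2\in\mathbb Z$, in which case $|N|=d-1$.

We have $|q^{n^2}z_\nu^n|=q^{(n-c_\nu)^2-c_\nu^2}$. So in each residue class, the index nearest to $c$ has the dominant weight. With (8), this gives
$$\Theta_n(z_\nu,w_\nu)=q^{n^2}z_\nu^n\,\bigl(f(n)+o(1)\bigr)\qquad(n\in N). \tag{9}$$
Let $\rho(t)=\operatorname{dist}(t,d\mathbb Z)$. For every $j$ we likewise have
$$|\Theta_j(z_\nu,w_\nu)|\le q^{\rho(j-c)^2-c^2+o(1)}, \tag{10}$$
with equality if $j$ is congruent modulo $d$ to an element of $N\setminus P$.

Since $|N|\ge d-1>h$, the set $N\setminus P$ is nonempty. By (9), there is no sequence of base points, so $|L_q|$ is base-point-free for small $q$. Write $\phi_q$, $R_q$, $F_q$ for the resulting map and loci.

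**Proposition 7.** *Let $(p_\nu)$ be normalized, and put $m=|N\cup P|$.*

*(a) If $p_\nu\in R_{q_\nu}$ for all $\nu$, then $m\le2h+1$.*

*(b) If $p_\nu\in F_{q_\nu}$ for all $\nu$, then $m\le2h+3$. If moreover some index is nodal, then $m\le2h+1$.*

*Proof.* **(a)** Near $p_\nu$, use the functions
$$Y=\bigl(y,\ (w_i)_{1\le i\le h},\ (\tilde w_i)_{i\text{ nodal}}\bigr),\qquad y=z/z_\nu,\quad \tilde w_i=q/w_i .$$
They locally embed $X_q$ in a fixed affine space, and $Y(p_\nu)\to Y^0=(1,w^0,0)$.

For $n\in N$, formula (8) extends $q^{-n^2}z_\nu^{-n}\Theta_n$ to a holomorphic function $H_{n,\nu}$ on a fixed small polydisc around $Y^0$. The estimate giving (9) shows that $H_{n,\nu}$ converges uniformly to
$$H_n=y^n\prod_{i\text{ not nodal}}(1-\lambda_i^nw_i)\prod_{i\text{ nodal}}\bigl(1-\lambda_i^nw_i-\lambda_i^{-n}\tilde w_i+w_i\tilde w_i(\cdots)\bigr).$$
Fix $n_0\in N\setminus P$. Near $Y^0$, the maps $\Psi_\nu=(H_{n,\nu}/H_{n_0,\nu})_{n\in N}$ converge, with their derivatives, to $\Psi=(H_n/H_{n_0})_{n\in N}$.

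If $p_\nu\in R_{q_\nu}$, then $d\Psi_\nu$ kills a unit vector at $Y(p_\nu)$. Passing to a limit, we find that
$$d\Psi(Y^0)\text{ has a nonzero kernel.} \tag{11}$$
Let $(\gamma,(\xi_i),(\tilde\xi_i))$ be a nonzero vector in this kernel. Taking logarithmic derivatives shows that
$$\gamma n-\sum_{i\text{ not nodal}}\frac{\xi_i\lambda_i^n}{1-w_i^0\lambda_i^n}-\sum_{i\text{ nodal}}(\xi_i\lambda_i^n+\tilde\xi_i\lambda_i^{-n})$$
is constant on $N\setminus P$. For $w\ne0$ we have
$$\frac{-t}{1-wt}=\frac1w+\frac{w^{-2}}{t-1/w}.$$
So, up to an additive constant, this is a function as in Proposition 4, with pole set $P$. (For a nodal index with $\xi_i=\tilde\xi_i=0$, take $\zeta_i=t$ and $\delta_i=0$.) Proposition 4(b), applied to the block $N$, gives $m-1\le2h$. This proves (a).

Statement (11) also holds if there are points $p'_\nu\ne p_\nu$ with the same image and with $Y(p'_\nu)\to Y^0$. In that case, take a limit of the unit vectors in the directions $Y(p'_\nu)-Y(p_\nu)$. So $m\le2h+1$ in this situation too.

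**(b)** Suppose that $m\ge2h+4$, or that $m\ge2h+2$ and some index is nodal. In either case
$$|N\setminus P|=m-|P|\ge h+3. \tag{12}$$
By (a), after passing to a subsequence there are points $p'_\nu\ne p_\nu$ with the same image. Normalize this second sequence and mark its data with primes. There are $\kappa_\nu\in\mathbb C^*$ with
$$\Theta_j(z_\nu,w_\nu)=\kappa_\nu\Theta_j(z'_\nu,w'_\nu)\quad\text{for all }j.$$

*We first show that $c\equiv c'\pmod d$.* Suppose not, and consider
$$\chi(t)=\rho(t-c)^2-\rho(t-c')^2\qquad\text{on }\mathbb R/d\mathbb Z.$$
This function is affine with nonzero slope on each of the two arcs between $c+d/2$ and $c'+d/2$. It takes each value at most twice, and its unique minimum is at $c'+d/2$.

By (12), there are three elements $n\in N\setminus P$ not congruent to any element of $P'$. They are distinct modulo $d$. Each is congruent to an element of $N'\setminus P'$, except possibly one with $n\equiv c'+d/2$. For each nonexceptional $n$, (10) gives
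$$\frac{\log|\kappa_\nu|}{\log q}+c^2-c'^2\longrightarrow\chi(n).$$
If there is no exception, $\chi$ takes one value three times, which is impossible. For an exceptional $n$, (10) shows that this limit is at most $\chi(n)=\min\chi$. That contradicts the uniqueness of the minimum.

Applying a fixed power of $T_0$ to the second sequence, we may thus assume $c'=c$ and $N'=N$. The set $N\setminus(P\cup P')$ has at least three elements. For each of them, (9) gives
$$\kappa_\nu=(z_\nu/z'_\nu)^n\bigl(f(n)/f'(n)+o(1)\bigr).$$
Comparing two of them shows that $|z_\nu/z'_\nu|$ is bounded away from $0$ and $\infty$. Along a subsequence, $z_\nu/z'_\nu\to u\in\mathbb C^*$. Therefore
$$u^n\prod_{i=1}^h\frac{1-w_i^0\lambda_i^n}{1-w_i'^{\,0}\lambda_i^n}\quad\text{is constant on }N\setminus(P\cup P').$$

Suppose $w^0\ne w'^{\,0}$. Then one of the pairs $(1-w_i^0t,\ 1-w_i'^{\,0}t)$ is nondegenerate, and any nodal index gives an anchored pair. The block $N$ gives a configuration of size at least $|N\cup P\cup P'|-1\ge m-1$. This contradicts Proposition 6.

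Hence $w^0=w'^{\,0}$, and $u^n$ is constant on $N\setminus P$. This set is a union of at most $h+1$ runs of consecutive integers. By (12) it contains two consecutive integers, so $u=1$. Then $Y(p'_\nu)\to Y^0$, and the remark following the proof of (a) gives $m\le2h+1$. This is a contradiction. ∎

## 6. Proofs of the main results

To bound dimensions, we need to find points with $m$ large, and points with a nodal index.

For $1\le l\le g$, let $E_l\subset X_q$ be the divisor
$$\Theta_0\bigl(q^{-2l/(g+1)}z,\ \lambda_1^{3dl}w_1,\dots,\lambda_h^{3dl}w_h\bigr)=0 .$$
It is a translate of a member of $|L_q|$, so it is ample.

**Lemma 8.** *Let $0\le r\le g$. If a normalized sequence lies on $E_1,\dots,E_r$, then $m\ge d-1+r$.*

*Proof.* At most one of the numbers $c+d/2+l/(g+1)$, $0\le l\le r$, is an integer. If the one with $l=0$ is not, then $|N|=d$.

Suppose the one with a given $l\ge1$ is not an integer. Then some multiple $n_l$ of $d$ satisfies $|n_l-c-l/(g+1)|<d/2$. Applying (9) to the translated sequence gives $f(n_l+3dl)=0$. Since $|n_l-c|<d$, the points $n_l+3dl\in P$ obtained in this way are distinct and lie outside $N$.

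So at least $r$ of the $r+1$ values of $l$ each add one to the basic count $d-1$. ∎

**Lemma 9.** *Every complete curve in $X_q$ contains a point with $|w_i|\in q^{1/2+\mathbb Z}$ for some $i$.*

*Proof.* Let $C$ be the normalization of a component. Since $|\lambda_i|=1$, each $\log|w_i|/\log q$ defines a map $C\to\mathbb R/\mathbb Z$. If all these maps omit $1/2$, they lift to harmonic functions on $C$ and are constant. Then $w$ is constant along the lift to $(\mathbb C^*)^g$ of any path in $C$.

No nontrivial element of $\langle T_0,\dots,T_h\rangle$ fixes $w$, because $q^k\lambda_i^{dl}=1$ implies $k=l=0$. So the map $C\to X_q$ lifts to $(\mathbb C^*)^g$. It is then constant, a contradiction. ∎

**Proof of Theorem 1.** Put $r=\max(0,2g+1-d)$. Then $r\le g$ and $d-1+r\ge2h+2$. We claim that for all sufficiently small $q$:

* (A) $R_q$ has no component of dimension $\ge r$;
* (B) $F_q$ has no component of dimension $\ge r+1$;
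* (C) $F_q=\emptyset$ if $d\ge2g+3$.

Suppose that one of these fails along a sequence $q\to0$.

If (A) fails, ampleness gives points of $R_q\cap E_1\cap\dots\cap E_r$. After normalizing, Lemma 8 gives $m\ge2h+2$. This contradicts Proposition 7(a).

If (B) fails, then $F_q\cap E_1\cap\dots\cap E_r$ contains a complete curve. Choose a point on it as in Lemma 9. A normalized subsequence then has a nodal index, and $m\ge2h+2$ by Lemma 8. This contradicts Proposition 7(b).

If (C) fails, a normalized sequence of points of $F_q$ has $m\ge d-1\ge2h+4$. This also contradicts Proposition 7(b). The claim follows.

Polarized abelian varieties of type $(1,\dots,1,d)$, up to translation of the line bundle, occur as the fibres of a projective family over an irreducible variety [BL, Chapter 8]. Base-point-freeness is an open condition on the base. Over that open set, $R$ and $F$ are the fibres of closed subsets of the total space. For $F$, this holds because it is the union of the supports of the length-two subschemes contracted by $\phi$, and the relative Hilbert scheme is proper. By upper semicontinuity of fibre dimension, (A)–(C) hold for the general $(X,L)$.

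Together with (1), statement (A) gives part 2, and (B) gives part 3 for $d\le2g+1$. For $d=2g+2$, (B) shows that $F$ is finite, and Iyer's theorem shows that it is nonempty. Part 1 follows from (C) and Iyer's theorem. ∎

**Proof of Corollary 2.** Choose a symplectic basis $a_1,b_1,\dots,a_g,b_g$ of $K(L)\cong\bigoplus_i(\mathbb Z/d_i)^2$. The subgroups $G_1=\langle a_1,\dots,a_{g-1}\rangle$ and $G_2=\langle b_1,\dots,b_{g-1}\rangle$ are isotropic. So $L$ descends to a line bundle $L_j$ on $X/G_j$, with $K(L_j)\cong G_j^\perp/G_j\cong(\mathbb Z/d_g)^2$ [BL, Chapter 6]. Thus $L_j$ has type $(1,\dots,1,d_g)$.

These quotients define finite correspondences between irreducible moduli spaces of the same dimension. Hence both $(X/G_j,L_j)$ are general when $(X,L)$ is, and both $L_j$ are very ample by Theorem 1.

Since $G_1\cap G_2=0$, two distinct points of $X$ remain distinct in at least one quotient. The quotient maps are étale. So the pulled-back sections separate points and tangent vectors of $X$. ∎
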